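# Large regularity of a projective curve is computed by a secant line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C\subset\mathbb P^r$ be an integral nondegenerate curve of degree $d$. Suppose that $n\ge 2d/3$ if $r=3$, and that $n\ge (d-r+4)/2$ if $r\ge4$. We prove that $C$ is $n$-regular if and only if it has no $(n+1)$-secant line. The curve may be singular, the characteristic is arbitrary, and both thresholds are optimal. This settles the multisecant problem of Gruson, Lazarsfeld and Peskine.

## 1. Introduction

Let $\Bbbk$ be an algebraically closed field, and let $C\subset \mathbb P^r_\Bbbk$, $r\ge3$, be an integral nondegenerate curve of degree $d$. It is *$n$-regular* if
$$H^1(\mathcal I_C(n-1))=H^2(\mathcal I_C(n-2))=0,$$
and $\operatorname{reg}C$ is the least such $n\ge1$. A line $L$ is *$l$-secant* if the scheme $C\cap L$ has length at least $l$. Let $\ell(C)$ be the maximal length of such an intersection. The ideal of an $n$-regular curve is generated in degrees $\le n$, so $\ell(C)\le\operatorname{reg}C$.

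### Previous results

Gruson, Lazarsfeld and Peskine [GLP], extending work of Castelnuovo, proved that $C$ is $(d-r+2)$-regular. For $d\ge r+2$ they proved that $C$ fails to be $(d-r+1)$-regular exactly when it has a $(d-r+2)$-secant line. They conjectured that secant lines continue to account for the failure of $n$-regularity down to about $n=2d/3$. (I cite the conjecture from memory. Nothing below depends on its exact wording, since we determine the optimal threshold for every $r$.)

D'Almeida [dA] proved the next case, $n=d-3$, for smooth complex curves in $\mathbb P^3$, with exceptions in low degree. Mukai [Mu] studied the related question of when a smooth space curve is cut out by surfaces of degree $n$. Noma [No] improved the bound of [GLP] for curves of positive arithmetic genus. The analogous problem for finite schemes was solved by Lee, Park and Woo [LPW]; see also [LP]. For arbitrary curves, I know of no earlier result covering more than the top few values of $n$.

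### New results

Put
$$N(d,r)=\begin{cases}\lceil 2d/3\rceil & \text{if } r=3,\\ \lceil (d-r+4)/2\rceil &\text{if } r\ge4.\end{cases}$$

**Theorem 1.** *If $n\ge N(d,r)$, then $C$ is $n$-regular if and only if it has no $(n+1)$-secant line. Equivalently,*
$$\ell(C)\le \operatorname{reg}C\le\max\{\ell(C),\,N(d,r)\}.$$

In particular, if $\operatorname{reg}C>N(d,r)$, then $\operatorname{reg}C$, $\ell(C)$ and the largest degree of a minimal generator of $I_C$ are all equal.

**Theorem 2.** *Let $\operatorname{char}\Bbbk=0$, $r\ge3$, $d\ge r+5$ and $n=N(d,r)-1$. There is a smooth nondegenerate rational curve of degree $d$ in $\mathbb P^r$ that is not $n$-regular and has no $(n+1)$-secant line.*

Irreducibility is needed in Theorem 1: Giaimo [Gi] found connected curves in $\mathbb P^4$ of maximal regularity without extremal secant lines.

### Method

The starting point is an idea of Braun and Cook [BC], used there to bound the degree of surfaces in $\mathbb P^4$. They combine a bound on the number of "sporadic zeros" of a space curve with the observation that a sporadic zero of high degree has a geometric cause. To find the cause, they truncate the ideal and identify the resulting larger scheme from its Hilbert function. This produces a multisecant line, provided the generator degrees of the generic initial ideal have a gap.

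We avoid the gap hypothesis by truncating a different ideal. A bound on the size of $\bigoplus_t H^1(\mathcal I_C(t))$ shows that nonvanishing in high degree is detected on a small finite subscheme $Z\subset C$. We take $Z$ minimal and truncate $I_Z$. This gives a lower bound for the length of $Z$, which contradicts Bézout's theorem unless $Z$ is collinear.

**Notation.** Write $S=\Bbbk[x_0,\dots,x_r]$. Let $h_X$ be the Hilbert function of a projective scheme $X$, and $|Z|$ the length of a finite scheme $Z$. Put $M=\bigoplus_t H^1(\mathcal I_C(t))$. This is an $S/I_C$-module of finite length, and $M_t=0$ for $t\le0$. Finally, put
$$c=\min\{r,4\},\qquad D=d-r+c .$$
Then $D\ge c$ and $N(d,r)=\lceil 2D/c\rceil$.

## 2. Minimal dependent finite schemes

Let $m\ge1$. Call a finite scheme $Z\subset\mathbb P^r$ an *$m$-circuit* if $h_Z(m)<|Z|$, while $h_{Z'}(m)=|Z'|$ for every proper subscheme $Z'$. Every finite scheme that fails to impose independent conditions on forms of degree $m$ contains an $m$-circuit.

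Throughout this section $Z$ is an $m$-circuit. Choose a linear form $x$ vanishing at no point of $Z$. Put
$$A=H^0(\mathcal O_Z),\qquad U_i=\{(F/x^i)|_Z: F\in S_i\}\subset A,\qquad \delta_i=h_Z(i)-h_Z(i-1).$$
Then $\dim U_i=h_Z(i)$, and $(\delta_i)$ is the Hilbert function of $S/(I_Z,x)$. Part (b) of the next lemma is the usual Cayley–Bacharach inequality (compare [GKR]).

**Lemma 2.1.**

(a) $h_Z(m)=|Z|-1$.

(b) *For $1\le a\le m$ we have $\delta_{m-a+1}+\dots+\delta_m\ge h_Z(a)-1$.*

(c) *If $\sigma\in A$ and $\sigma U_m\subset U_m$, then $\sigma\in\Bbbk$.*

*Proof.* Part (a) follows by considering a subscheme of colength one. So $U_m=\ker\psi$ for a nonzero functional $\psi$ on $A$.

If $\psi$ vanished on a nonzero ideal of $A$, the proper subscheme defined by that ideal would impose dependent conditions in degree $m$. Hence the pairing $(u,v)\mapsto\psi(uv)$ is nondegenerate. The spaces $U_a$ and $U_{m-a}$ are orthogonal, so
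$$h_Z(a)+h_Z(m-a)\le |Z|=h_Z(m)+1.$$
This is (b).

In (c), the functional $u\mapsto\psi(\sigma u)$ vanishes on $\ker \psi$, so it equals $\lambda\psi$ for some $\lambda\in\Bbbk$. Nondegeneracy gives $\sigma=\lambda$. ∎

We use the following cases of the theorems of Macaulay and Gotzmann ([Go], [BH, §§4.2–4.3]). Let $\mathfrak b$ be a homogeneous ideal in a polynomial ring $P$, let $t\ge1$, and let $p=\dim(P/\mathfrak b)_t$.

* **(M)** If $p\le t$, then $\dim (P/\mathfrak b)_{t+1}\le p$. If $p=t+1+e$ with $0\le e\le t-1$, then $\dim (P/\mathfrak b)_{t+1}\le p+1$.
* **(G)** Suppose that equality holds in the second case and that $\mathfrak b$ is generated in degrees $\le t$. Then $\dim(P/\mathfrak b)_\nu=\nu+1+e$ for all $\nu\ge t$, and $\mathfrak b$ is $t$-regular.

The first assertion of (G) is Gotzmann's persistence theorem. For the second, his regularity theorem shows that the saturation of $\mathfrak b$ is $(e+1)$-regular. It therefore agrees with $\mathfrak b$ in degrees $\ge t$.

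The next lemma is the truncation step. Truncating at a degree of maximal growth is also the technique of [BGM].

**Lemma 2.2.** *Suppose that $1\le t\le m$, $\delta_t\le 2t$ and $\delta_{t+1}>\delta_t$. Then $h_Z(a)-1\le a\,\delta_t$ for $1\le a\le t$.*

*Proof.* By (M), $\delta_t=t+1+e$ with $0\le e\le t-1$, and $\delta_{t+1}=\delta_t+1$. Let $J$ be the ideal generated by the elements of $I_Z$ of degree $\le t$. Bars denote reduction modulo $x$.

We have $\dim(\bar S/\bar J)_t=\delta_t$ and $\dim(\bar S/\bar J)_{t+1}\ge\delta_{t+1}$. By (M) and (G), $\bar J$ is $t$-regular and $\bar S/\bar J$ has Hilbert polynomial $\nu+1+e$.

*Step 1: $x$ is a nonzerodivisor on $S/J$.* Let $f_1,\dots,f_p$ be generators of $J$ of degree $\le t$. The syzygies of the $\bar f_i$ are generated in degrees $\le t+1$. Lift such a generating syzygy to $(a_i)$ over $S$. Then $\sum a_if_i=xg$ with $\deg g\le t$. Since $x$ is a nonzerodivisor modulo $I_Z$, we get $g\in I_Z$, and hence $g\in J$.

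It follows that $\sum b_if_i\in xJ$ whenever $\sum\bar b_i\bar f_i=0$. Thus $J\cap(x)=xJ$, as required.

Consequently $J$ is saturated and $t$-regular. It defines a scheme $Y\supset Z$ with
$$H^0(\mathcal O_Y(\nu))=(S/J)_\nu\qquad(\nu\ge t).$$

*Step 2: $H^0(\mathcal O_Y)=\Bbbk$.* Let $\sigma\in H^0(\mathcal O_Y)$. Multiplication by $\sigma$ preserves $H^0(\mathcal O_Y(m))=(S/J)_m$, so $\sigma|_Z$ preserves $U_m$. By Lemma 2.1(c), $\sigma|_Z$ is a constant $\lambda$.

The section $(\sigma-\lambda)x^t$ lies in $(S/J)_t=(S/I_Z)_t$ and vanishes on $Z$, so it is zero. By Step 1, $\sigma=\lambda$.

*Step 3: the estimate.* The scheme $Y'=Y\cap\{x=0\}$ has Hilbert polynomial $\nu+1+e$. It therefore contains a line $L$, and $\ker(\mathcal O_{Y'}\to\mathcal O_L)$ has finite length $e$. So $h^0(\mathcal O_{Y'}(\nu))=\nu+1+e$ for all $\nu\ge0$. The exact sequences
$$0\to\mathcal O_Y(\nu-1)\to\mathcal O_Y(\nu)\to\mathcal O_{Y'}(\nu)\to0$$
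now give, for $a\le t$,
$$h_Z(a)\le h^0(\mathcal O_Y(a))\le 1+\sum_{\nu=1}^a(\nu+1+e)\le 1+a\,\delta_t.\qquad∎$$

**Proposition 2.3.** *If $1\le a\le i\le m-a+1$, then*
$$\delta_i\ \ge\ \min\Big\{2i+1,\ \frac{h_Z(a)-1}{a}\Big\}.$$

*Proof.* Assume $\delta_i\le2i$. If $\delta_i\ge\delta_{i+1}\ge\dots\ge\delta_m$, then Lemma 2.1(b) gives $a\delta_i\ge h_Z(a)-1$.

Otherwise, let $t\in[i,m-1]$ be the first index with $\delta_{t+1}>\delta_t$. Then $\delta_t\le\delta_i\le2t$, and Lemma 2.2 gives $h_Z(a)-1\le a\delta_t\le a\delta_i$. ∎

## 3. The Hilbert function of the curve

The estimates in this section are of the classical Castelnuovo–Halphen type (compare [Ha, Ch. 3]). We prove them because we need them in every degree and every characteristic.

Let $K=\Bbbk(y_0,\dots,y_r)$ and $\eta=\sum y_ix_i$. Let $H=\{\eta=0\}\subset\mathbb P^r_K$ be the generic hyperplane, and put $\Gamma=C_K\cap H$. From
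$$0\to\mathcal I_{C_K}(-1)\to\mathcal I_{C_K}\to\mathcal I_{\Gamma/H}\to0$$
we obtain
$$h_C(i)-h_C(i-1)=h_\Gamma(i)+\kappa_i,\tag{1}$$
where
$$\kappa_i=\dim\operatorname{coker}\big((I_C)_i\otimes K\to (I_{\Gamma/H})_i\big)=\dim\ker\big(\eta:M_{i-1}\otimes K\to M_i\otimes K\big).$$
For $r=3$, $\kappa_i$ is the number of sporadic zeros of degree $i$ in [BC]. Since $M_0=0$, we have $\kappa_1=0$ and $h_\Gamma(1)=r$.

The inequality in the next lemma is a case of the linear Kneser theorem of [HLX].

**Lemma 3.1.** *We have $\Gamma=\operatorname{Spec}\Lambda$ for a separable field extension $\Lambda/K$ of degree $d$. For nonzero $K$-subspaces $V,W\subset\Lambda$, the span $VW$ of their products satisfies*
$$\dim VW\ge\min\{d,\ \dim V+\dim W-1\}.$$

*Proof.* By Bertini's theorem, $\Gamma$ is étale over $K$. The linear forms vanishing at a point of $C$ form a vector bundle over $C$. Those vanishing at two distinct points form a vector bundle over $C\times C\setminus\Delta$. Both total spaces are integral. Hence so are their generic fibres over the space of linear forms, namely $\Gamma$ and $\Gamma\times_K\Gamma\setminus\Delta$.

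So $\Lambda$ is a field, and the Galois action on its $d$ embeddings is doubly transitive, hence primitive. Thus $\Lambda/K$ has no proper intermediate field.

Rescale so that $1\in V$, and induct on $\dim V$. The case $\dim V=1$ is trivial, so let $\dim V>1$. If $VW\subset W$, then $W$ is a module over $K[V]=\Lambda$, so $W=\Lambda$. Otherwise choose $w\in W$ with $wV\not\subset W$, and put
$$V'=V\cap w^{-1}W,\qquad W'=W+wV.$$
Then $1\in V'\subsetneq V$, $V'W'\subset VW$, and $\dim V'+\dim W'=\dim V+\dim W$. Apply the induction hypothesis to $V',W'$. ∎

Let $V_i\subset\Lambda$ be the $K$-span of the $F/x_0^i$ with $F\in S_i$. Then $\dim V_i=h_\Gamma(i)$ and $V_iV_j=V_{i+j}$. Hence
$$h_\Gamma(i+j)\ge\min\{d,\ h_\Gamma(i)+h_\Gamma(j)-1\},\qquad h_\Gamma(i)\ge\min\{d,\ (r-1)i+1\}.\tag{2}$$

The next lemma is in the spirit of the lifting theorems of Strano [St] and Huneke–Ulrich [HU].

**Lemma 3.2.** *If $h_\Gamma(2)=2r-1<d$, then $\kappa_2=0$.*

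*Proof.* Take orthogonal complements for the trace form of $\Lambda$. We have $V_1V_2^\perp\subset V_1^\perp$, and Lemma 3.1 gives
$$\dim V_1V_2^\perp\ge r+(d-2r+1)-1=\dim V_1^\perp.$$
So $V_1V_2^\perp=V_1^\perp$. Therefore $\xi V_1\subset V_2$ implies $\xi\in V_1$. Since $H^1(\mathcal I_{\Gamma/H}(i))=\Lambda/V_i$, no nonzero element of $H^1(\mathcal I_{\Gamma/H}(1))$ is killed by all linear forms.

Let $\alpha\in M_1\otimes K$ satisfy $\eta\alpha=0$. Differentiating with respect to $y_i$ gives $x_i\alpha=-\eta\,\partial\alpha/\partial y_i$. So the image of $\alpha$ in $H^1(\mathcal I_{\Gamma/H}(1))$ is killed by every $x_i$, and is therefore zero. Hence $\alpha\in\eta(M_0\otimes K)=0$. ∎

**Proposition 3.3.** *Assume $M\ne0$. If $r\le4$, assume also that $C$ lies on no integral surface of degree $r-1$. Then for all $t\ge0$,*
$$h_C(t)\ge1+\sum_{i=1}^t\min\{d,\ ci+r-c\}.$$

*Proof.* If $r\ge5$, then $(r-1)i+1\ge4i+r-4$ for $i\ge1$, so (1) and (2) suffice. Let $r\in\{3,4\}$, so that $c=r$. If $d\le2r-1$, then (1) and (2) again suffice. So assume $d\ge2r$.

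*Claim: $h_\Gamma(2)\ge2r$.* Otherwise $h_\Gamma(2)=2r-1$, and Lemma 3.2 gives $h_C(2)=3r$. For $r=3$ this puts $C$ on a quadric, which is excluded.

For $r=4$ it puts $C$ on three independent quadrics $Q_1,Q_2,Q_3$, necessarily irreducible. If the quartic surface $Q_1\cap Q_2$ is integral, then $Q_1\cap Q_2\cap Q_3$ is a complete intersection curve of degree $8\le d$. It then equals $C$, so $M=0$. If $Q_1\cap Q_2$ is not integral, then $C$ lies on an integral surface of degree $\le3$. That surface is nondegenerate, so it has degree $3$. Both outcomes are excluded, and the claim follows.

Put $q=3$ if $r=3$, and $q=2$ if $r=4$. If $h_\Gamma(q)\ge rq+1$, then (2) gives $h_\Gamma(i+q)\ge\min\{d,h_\Gamma(i)+rq\}$. Hence $h_\Gamma(i)\ge\min\{d,ri\}$ for all $i$, and we are done. So assume $h_\Gamma(q)\le rq$.

*Claim: $\Gamma$ lies on a complete intersection curve $E\subset H$ of degree $r$, integral over $K$, with $\omega_E\cong\mathcal O_E$.* If $r=3$, the closed point $\Gamma$ lies on a cubic and on no conic, so the cubic is integral.

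If $r=4$, then $h_\Gamma(2)=8$, so $\Gamma$ lies on exactly two independent quadrics. They are irreducible over $K$ and meet in a quartic curve $E$. Let $E'$ be an integral component of $E$ containing $\Gamma$, and suppose $E'\ne E$. Let $E''$ be the curve linked to $E'$ by $E$, so that $\mathcal I_{E'/E}\cong\omega_{E''}$. For an integral curve $T\subset E''$ we have
$$h^0(\omega_{E''}(2))=h^1(\mathcal O_{E''}(-2))\ge h^1(\mathcal O_T(-2))=h^1(\mathcal O_T(-1))+\deg T>0.$$
So some quadric contains $E'$ but not $E$. This is a third quadric through $\Gamma$, a contradiction. The claim follows.

Put $\mathcal J=\mathcal I_{\Gamma/E}$. For $i\ge1$,
$$h_\Gamma(i)=ri-h^0(\mathcal J(i))=d-h^1(\mathcal J(i)).$$
We are done unless $h_\Gamma(i_0)<\min\{d,ri_0\}$ for some $i_0$, and then $i_0\ge3$. In that case Serre duality gives nonzero maps
$$\mathcal O_E\to\mathcal J(i_0)\to\mathcal O_E.$$
Both are injective, since the sheaves are torsion-free of rank one. Their composite is a nonzero constant, so $\mathcal J(i_0)\cong\mathcal O_E$.

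Thus $i_0=d/r$ is the only exceptional index, and $h_\Gamma(i_0)=d-1$. Moreover $\Gamma$ is the complete intersection of $E$ with a form of degree $i_0$, so $I_{\Gamma/H}$ is generated in degrees $\le i_0$.

If $\kappa_i=0$ for all $i\le i_0$, then every $\kappa_i$ vanishes. Then $\eta$ is injective on the finite length module $M\otimes K$, which forces $M=0$. Hence $\kappa_i\ge1$ for some $i\le i_0$. When (1) is summed, this compensates for the deficit of $1$ at $i_0$. ∎

Curves on the excluded surfaces are handled directly.

**Lemma 3.4.** *Suppose that $r\le4$, that $C$ lies on an integral surface $X$ of degree $r-1$, and that $M_m\neq0$. Then $C$ has an $(m+2)$-secant line.*

*Proof.* By the classification of surfaces of minimal degree [EH], $X$ is either a cone over a rational normal curve or the smooth scroll $\mathbb P(\mathcal E)$, where $\mathcal E=\mathcal O_{\mathbb P^1}(1)\oplus\mathcal O_{\mathbb P^1}(r-2)$.

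The coordinate ring of the cone is $B[z]$, with $B$ a normal domain of dimension two. Since $\operatorname{Cl}(B[z])=\operatorname{Cl}(B)$, the ideal of $C$ in $B[z]$ is isomorphic to $\mathfrak a[z]$ for a divisorial ideal $\mathfrak a$ of $B$. This is a maximal Cohen–Macaulay module. So $S/I_C$ has depth two and $M=0$, a contradiction.

Thus $X$ is the smooth scroll. It is arithmetically Cohen–Macaulay, so $M_m=H^1(\mathcal O_X(m\mathsf h-C))$, where $\mathsf h$ is the hyperplane class. Write $C\sim a\mathsf h+b\mathsf f$, with $\mathsf f$ a ruling.

If $a\ge m+2$, the rulings are $(m+2)$-secant lines. If $a=m+1$, the cohomology group vanishes. If $a\le m$, it equals
$$H^1\big(\mathbb P^1,(\operatorname{Sym}^{m-a}\mathcal E)(-b)\big),$$
and its nonvanishing means $m-a-b\le-2$. The directrix line then meets $C$ in length $a+b\ge m+2$. ∎

## 4. Proof of Theorem 1

Let $n\ge N(d,r)$ and put $m=n-1$. Then $m\ge1$ and
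$$cn\ge2D,\qquad 2n\ge d-r+4.\tag{3}$$
For $r=3$, the second inequality holds because $4d/3\ge d+1$. Suppose that $C$ is not $n$-regular. We must find an $(m+2)$-secant line.

**Step 0: reductions.** For $t\ge m$ we have $(r-1)t+1\ge2n+r-4\ge d$. By (2), $H^1(\mathcal I_{\Gamma/H}(t))=0$. Therefore
$$H^2(\mathcal I_{C_K}(t-1))\to H^2(\mathcal I_{C_K}(t))$$
is injective for all $t\ge m$, and Serre vanishing gives $H^2(\mathcal I_C(n-2))=0$. Hence $M_m\ne0$.

By Lemma 3.4, we may assume that Proposition 3.3 applies. Put
$$s=\lfloor D/c\rfloor,\qquad \varepsilon(t)=td+1-h_C(t).$$
Then $1\le s\le n/2$, and Proposition 3.3 gives
$$\varepsilon(t)\le\sum_{i=1}^{\min\{t,s\}}(D-ci)\qquad(t\ge0),\tag{4}$$
$$h_C(t)\ge1+\frac{c\,t(t+1)}2\qquad(0\le t\le s).\tag{5}$$

**Step 1: a circuit on a hypersurface of low degree.** Restricting successively to a hyperplane shows that $h^0(\mathcal O_C(t))\le td+1$ for $t\ge0$. So $\dim M_t\le\varepsilon(t)$. Since $m-s\ge0$ and $D<c(s+1)$, inequalities (4) and (5) give
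$$\dim M_{m-s}\le\sum_{i=1}^s c(s+1-i)=\frac{c\,s(s+1)}2<h_C(s).$$

Choose a nonzero functional $\varphi$ on $M_m$. By this inequality, the linear map
$$(S/I_C)_s\to (M_{m-s})^*,\qquad F\mapsto\big(\xi\mapsto\varphi(F\xi)\big),$$
has a nonzero element $F$ in its kernel. Multiplication $F:M_{m-s}\to M_m$ is then not surjective.

Let $W=C\cap\{F=0\}$. Since $C$ is integral, $W$ is finite and the sequence
$$0\to\mathcal O_C(m-s)\xrightarrow{F}\mathcal O_C(m)\to\mathcal O_W(m)\to0$$
is exact. If $S_m\to H^0(\mathcal O_W(m))$ were surjective, we would have
$$H^0(\mathcal O_C(m))=(S/I_C)_m+F\cdot H^0(\mathcal O_C(m-s)),$$
that is, $M_m=FM_{m-s}$. So it is not surjective, and $W$ contains an $m$-circuit $Z$.

Let $j$ be the least degree of a form vanishing on $Z$ but not on $C$. Then
$$1\le j\le s\le n/2,\qquad h_Z(j-1)=h_C(j-1).$$

**Step 2: an upper bound for $Z$.** The space $(I_Z/I_C)_j$ has dimension $u=h_C(j)-h_Z(j)\ge1$. Choose $u-1$ distinct points of $C$ outside $Z$. Some nonzero element of this space vanishes at all of them, so Bézout's theorem gives $|Z|+u-1\le jd$. Using Lemma 2.1(a), we can write this as
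$$1+\sum_{i=j+1}^m\delta_i=|Z|-h_Z(j)\le\varepsilon(j).\tag{6}$$

**Step 3: $j=1$.** Suppose $j\ge2$, and put $a=j-1$. By (5),
$$\frac{h_Z(a)-1}{a}=\frac{h_C(a)-1}{a}\ge\frac{cj}2 .$$
Note that $m-a=n-j\ge j$.

For $j+1\le i\le m-a$ we have $2i+1>2j\ge cj/2$, because $c\le4$. Proposition 2.3 therefore gives $\delta_i\ge cj/2$ for these $i$. By Lemma 2.1(b), the remaining $a$ terms $\delta_{m-a+1},\dots,\delta_m$ have sum at least $a\cdot cj/2$. So (6) yields
$$\varepsilon(j)\ge1+\frac{cj}2(m-j).$$
On the other hand, (4) and (3) give
$$\varepsilon(j)\le jD-\frac{cj(j+1)}2\le\frac{cj}2(n-j-1)=\frac{cj}2(m-j).$$
This is a contradiction.

**Step 4: $Z$ is collinear.** Now $j=1$, and $\varepsilon(1)=d-r$. If $Z$ is not contained in a line, then $h_Z(1)\ge3$. Proposition 2.3 with $a=1$ gives $\delta_i\ge2$ for $1\le i\le m$. Then (6) gives
$$2n-3=1+2(m-1)\le d-r,$$
contradicting (3).

So $Z$ lies on a line $L$. A subscheme of a line of length at most $m+1$ imposes independent conditions in degree $m$. Hence $|C\cap L|\ge|Z|\ge m+2=n+1$. ∎

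## 5. Proof of Theorem 2

Here $n=N(d,r)-1\ge4$. Put $m=n-1$. We use the following criterion.

Let $C$ be a smooth rational curve of degree $d$, and let $T$ be a smooth rational curve of degree $e$. Suppose that $Z=C\cap T$ satisfies
$$em+2\le|Z|\le dm+1.$$
Then $H^0(\mathcal O_C(m))$ surjects onto $H^0(\mathcal O_Z(m))$, while the image of $S_m$ there has dimension at most $em+1$. So $M_m\ne0$, and $C$ is not $n$-regular.

### The case $r\ge5$

Here $2n\le d-r+3$. On the rational normal scroll $X=S(2,r-3)\subset\mathbb P^r$, take a general curve
$$C\in|\mathsf h+(d-r+1)\mathsf f|.$$
It is smooth, rational and nondegenerate, of degree $d$. It meets a directrix conic in length $d-r+3\ge2m+2$, so it is not $n$-regular.

The surface $X$ is cut out by quadrics, and its only lines are the rulings, which meet $C$ once. Hence $\ell(C)=2$.

### The case $r=4$

Here $2n\le d-1\le2n+1$. Choose distinct $z_1,\dots,z_{d-1}\in\Bbbk$ and general $w_1,\dots,w_{d-1}\in\Bbbk$. Put $f=\prod(z-z_i)$. For $\nu=0,1,2$, let $g_\nu$ be the polynomial of degree $\le d-2$ with $g_\nu(z_i)=w_i^\nu$. Consider the map
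$$\mathbb P^1\to\mathbb P^4,\qquad z\mapsto(g_0:g_1:g_2:f:zf).$$

Away from the $z_i$, the last two coordinates recover $z$. The $z_i$ are simple zeros of $f$, and they map to distinct points of a smooth conic in the plane $\Pi=\{x_3=x_4=0\}$. So the map is an embedding. Its image $C$ is nondegenerate of degree $d$. It meets the conic in $d-1\ge 2m+2$ points, so it is not $n$-regular.

A line $L$ meeting $\Pi$ lies in a hyperplane containing $\Pi$. That hyperplane section of $C$ contains $C\cap\Pi$ with colength one. Hence $|C\cap L|\le3$.

A line disjoint from $\Pi$ has equations $x_\nu=a_\nu x_3+b_\nu x_4$ for $\nu=0,1,2$. Suppose it is $(n+1)$-secant. Pull these equations back to binary forms and remove a common factor of degree $n+1$. We obtain polynomials $p_0,p_1,p_2$ of degree $\le d-n-1$, not all zero, with
$$p_\nu(z_i)=w_i^\nu\, p_0(z_i)\quad\text{for all } i,\nu.$$

The condition that this linear system has only the zero solution is open in $(w_i)$, so it suffices to verify it for one choice. Let the $w_i$ take three distinct values, each at most $n-1$ times. This is possible because $d-1\le2n+1\le3(n-1)$. Change basis so that the three vectors $(1,w,w^2)$ become the coordinate vectors. Each of the three transformed polynomials then has at least $d-n$ zeros, so it vanishes.

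Thus $C$ has no $(n+1)$-secant line.

### The case $r=3$

Here $3n\le2d-1$. Identify $\mathbb P^3$ with the space of binary cubics, and let $T$ be the twisted cubic of cubes. The map $(l_1,l_2)\mapsto l_1^2l_2$ is a bijection $\mu$ from $\mathbb P^1\times\mathbb P^1$ onto the quartic discriminant surface $X$. In coordinates,
$$\mu(\alpha,\beta)=(1:2\alpha+\beta:\alpha^2+2\alpha\beta:\alpha^2\beta).$$

Let $C$ be the image of the graph $\beta=\alpha^{d-2}$. Its parametrization is injective. It can ramify at a finite point only if $\beta=\alpha$ and $d\beta/d\alpha=-2$. But $d\beta/d\alpha\in\{0,d-2\}$ wherever $\beta=\alpha$. The point $\infty$ is symmetric to $0$. So $C$ is a smooth nondegenerate rational curve of degree $d$.

The equations $x_1^2-3x_0x_2$, $x_1x_2-9x_0x_3$ and $x_2^2-3x_1x_3$ of $T$ pull back to
$$(\alpha-\beta)^2,\qquad 2\alpha(\alpha-\beta)^2,\qquad \alpha^2(\alpha-\beta)^2.$$
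So $\mu^{-1}(T)$ is twice the diagonal, and $|C\cap T|=2(d-1)\ge3m+2$. Hence $C$ is not $n$-regular.

A line not contained in $X$ meets $C$ in length at most $4$. Since $\mu^*\mathcal O(1)=\mathcal O(2,1)$, the lines in $X$ are the images of the fibres $\{\alpha_0\}\times\mathbb P^1$. Using the action of $PGL_2$, assume that $\alpha_0=0$ and that the graph meets this fibre at a finite value of $\beta$. The ideal of the line pulls back to $(\alpha^2+2\alpha\beta,\ \alpha^2\beta)$, which contains $\alpha^3$. Since $\alpha$ is a local parameter on the graph, the line meets $C$ in length at most $3$.

Thus $\ell(C)\le4\le n$. ∎
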